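\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Real surfaces without real points and sums of five squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of squares in Hilbert's 17th problem is studied for polynomials in
three variables. We show that a non-negative polynomial $f$ is a sum of five
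squares in $\R(x,y,z)$ if the double solid $w^2=f$ is uniruled, or if it is a
non-singular double octic. For the proof we find, on the double solid, a
surface in whose function field $-1$ is a sum of two squares. Here we use the
action of the complex conjugation on the cohomology lattice of the surface and
the variation of its periods.

As an application, five squares are enough for every non-negative polynomial of
degree at most $6$, and for every non-singular one of degree $8$. The published
bounds are seven and eight respectively. The number five is the best possible
in each of the degrees $4$, $6$, $8$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A polynomial $f\in\R[x_1,\dots,x_n]$ is called non-negative if it takes no
negative values on $\R^n$. By Artin \cite{Artin}, it is then a sum of squares
in the field $\R(x_1,\dots,x_n)$. By Pfister \cite{Pfister}, $2^n$ squares are
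enough. Everywhere below, a sum of squares means a sum of squares of rational
functions. We call $f$ non-singular if its homogenization defines a
non-singular hypersurface in the complex projective space.

For $n=2$ the number of squares which one needs is known in each degree. It is
three in degree at most $4$ by Hilbert \cite{Hilbert}, and it is four starting
from degree $6$ by Cassels, Ellison and Pfister \cite{CEP}.
Colliot-Th\'el\`ene \cite{CT} related the second result to the
Noether--Lefschetz theorem.

Our subject is the analogue of Hilbert's result for $n=3$. We attach to
$f\in\R[x,y,z]$ its {\it double solid}, the threefold $w^2=f(x,y,z)$. We prove
that {\it a non-negative $f$ is a sum of five squares if its double solid is
uniruled, or if $f$ is non-singular of degree $8$.} See Theorems
\ref{thm:uniruled} and \ref{thm:octic}. In terms of the degree, this gives the
following.

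\medskip

\noindent
{\it Degrees $4$ and $6$.} Benoist \cite{Benoist17} lowered Pfister's bound
from eight to seven, over any real closed field. We show that over $\R$
{\it every non-negative polynomial of these degrees is a sum of five squares.}

\medskip

\noindent
{\it Degree $8$.} We know of no published improvement of Pfister's bound. It
was suggested in the introduction of \cite{Benoist17} that the bound seven
should fail in this degree, since the double solid is no longer rationally
connected. We show that {\it every non-singular non-negative polynomial of
degree $8$ is a sum of five squares.}

\medskip

A very general positive polynomial of degree $4$, $6$ or $8$ is not a sum of
four squares. Thus {\it five is the exact number in all these cases}; see
Theorem \ref{thm:degrees}.

The plan of the proof is to subtract from $f$ one square $\alpha^2$ so that the
difference becomes a sum of four squares. By Knebusch's norm theorem
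\cite{Knebusch}, it is enough that $f-\alpha^2\ge 0$ and that $-1$ is a sum of
two squares on the surface $f=\alpha^2$. This surface lies on the double solid
and has no real points. The complex conjugation acts on its cohomology lattice.
An elementary property of discriminant groups \cite{Nikulin} gives a coset of
anti-invariant classes which cannot come from real line bundles
(Sect.~\ref{sec:lattice}). It remains to move $\alpha$, keeping it real, until
one of these classes becomes algebraic (Sect.~\ref{sec:periods}).

We mention the origin of these ideas. Real Noether--Lefschetz loci were applied
to sums of squares by Benoist \cite{Benoist18}, who proved that sums of three
squares are dense among non-negative polynomials in two variables. Voisin
\cite{Voisin} found that on uniruled and Calabi--Yau threefolds there are linear
systems of surfaces with enough parameters to make cohomology classes algebraic;
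for the real version of her problem see \cite{BW}. The infinitesimal criterion
used in these papers is difficult to check at real points. We use instead the
Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. It was applied to the
density of complex Hodge loci by Eterovi\'c and Scanlon \cite{ES} and by Khelifa
and Urbanik \cite{KU}.

Sect.~\ref{sec:general} contains the general results. In
Sects.~\ref{sec:rc}--\ref{sec:octic} we apply them to three classes of double
solids, and in Sect.~\ref{sec:application} we return to polynomials of a given
degree.

Our method is transcendental. It gives no bound for the degrees of the
denominators, and it says nothing about non-archimedean real closed fields. It
also leaves open those singular polynomials of degree $8$ whose double solid is
not uniruled.

\section{Real surfaces of level two in linear systems on real threefolds}
\label{sec:general}

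\subsection{The cohomology lattice of a real surface without real points}
\label{sec:lattice}

The {\it level} of a field is the least number of squares whose sum is $-1$.
The level of an integral variety over $\R$ is the level of its function field.
The words {\it simply-connected, uniruled} and {\it rationally connected}, as
well as Betti and Hodge numbers, always refer to the complexification.

Let $S$ be a non-singular projective real surface which is simply-connected and
has $S(\R)=\emptyset$. The complex conjugation $\varphi$ acts on $S(\C)$ freely
and preserves the orientation. The lattice $L=H^2(S(\C),\Z)$ is unimodular. We
put
$$
L_\pm=\{x\in L\ |\ \varphi^\ast x=\pm x\}.
$$
The Lefschetz fixed point formula gives $2+\rk L_+-\rk L_-=0$. Therefore
\begin{equation}
\rk L_-=\rk L_++2=p_g(S)+\tfrac12h^{1,1}(S)+1.
\label{eq:rank}
\end{equation}

A class $c\in L_-$ is called {\it real} if it is the first Chern class of a
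$C^\infty$ complex line bundle having an anti-linear involution which covers
$\varphi$. Otherwise $c$ is called {\it quaternionic.} These notions depend only
on the manifold $S(\C)$ with its involution.

\begin{lemma}
\label{lem:coset}
There exists $c\in L_-$ such that all classes of the coset $c+2L_-$ are
quaternionic.
\end{lemma}

\begin{proof}
Real classes form a subgroup of $L_-$. For any line bundle $N$, the bundle
$N\otimes\varphi^\ast\overline N$ has an anti-linear involution. Its class is
$c_1(N)-\varphi^\ast c_1(N)$. Thus the subgroup contains $2L_-$, and it is enough
to show that it is different from $L_-$.

The product of two real classes is even. Indeed, let $N_1$, $N_2$ be the
corresponding bundles. Since $\varphi$ is free, $N_1\oplus N_2$ descends to a
real vector bundle of rank $4$ on $S(\C)/\varphi$. A transversal section of the
latter lifts to a transversal section of $N_1\oplus N_2$ with an even number of
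zeros.

Assume that all products on $L_-$ are even. Then $\frac12L_-\subset L_-^\ast$,
and the group $L_-^\ast/L_-$ needs $\rk L_-$ generators. But $L_+$ and $L_-$ are
orthogonal complements of each other in a unimodular lattice, so that
$L_-^\ast/L_-\cong L_+^\ast/L_+$ (see \cite{Nikulin}). The last group has
$\rk L_+$ generators. This contradicts \eqref{eq:rank}.
\end{proof}

\begin{lemma}
\label{lem:level}
If some quaternionic class has Hodge type $(1,1)$, then the level of $S$ is at
most $2$.
\end{lemma}

\begin{proof}
Let $N$ be a holomorphic line bundle with this class. The conjugate holomorphic
bundle $\varphi^\ast\overline N$ has the same class. It is isomorphic to $N$
because $H^1(S,\cO_S)=0$. Thus $\varphi$ lifts to an anti-holomorphic
automorphism $\psi$ of $N$ which is anti-linear on the fibres. Its square is a
non-zero constant. This constant commutes with $\psi$, so it is real. After
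rescaling, $\psi^2=\pm1$. Since the class is quaternionic, $\psi^2=-1$.

Take a non-zero rational section $s$ of $N$ and write $\psi(s)=us$, where
$u=u_1+iu_2$ with $u_1,u_2\in\R(S)$. Then $-s=\psi(us)=\overline uus$, that is,
$u_1^2+u_2^2=-1$.
\end{proof}

We shall need the following known consequence. For rational surfaces it is due
to Parimala and Sujatha \cite{PS}.

\begin{corollary}
\label{cor:ruled}
Let $S$ be an integral real surface whose function field is not formally real.
If the components of $S_\C$ are uniruled, then the level of $S$ is at most $2$.
\end{corollary}

\begin{proof}
If $S_\C$ is reducible, then $\R(S)$ contains $\C$. Otherwise we replace $S$ by
a non-singular projective model. It has no real points. If $S_\C$ is rational,
then all classes have type $(1,1)$, and we apply Lemmas \ref{lem:coset} and
\ref{lem:level}.

If $S_\C$ is birationally ruled over a curve of positive genus, the ruling is
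unique. Hence $\R(S)$ is the function field of a conic over $\R(\Gamma)$, where
$\Gamma$ is a real curve. This conic has no point over any real closure of
$\R(\Gamma)$, since $\R(S)$ is not formally real. By Witt \cite{Witt}, an element
of the Brauer group of $\R(\Gamma)$ is zero if it is zero over all real closures.
Therefore the class of the conic is the quaternion algebra $(-1,-1)$. This
algebra then splits over $\R(S)$, which is our statement.
\end{proof}

\subsection{Periods of real surfaces in a linear system}
\label{sec:periods}

Let $Y$ be a non-singular projective real threefold, and $M$ a very ample line
bundle on $Y$ defined over $\R$. We denote by $B\subset|M|$ the complex variety
of non-singular members, and by $S_b$ the surface given by $b\in B$. Let $V_b$
be the orthogonal complement to $H^2(Y,\Q)$ in $H^2(S_b,\Q)$, that is, the
vanishing cohomology. These spaces form a polarized variation of Hodge
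structure on $B$. We put $h=p_g(S_b)$ and consider the following conditions.

\medskip

(A) {\it $Y$ is simply-connected and $H^2(Y,\cO_Y)=0$.}

\medskip

(B) {\it $h\ge2$ and $h^{1,1}(S_b)\ge 2b_2(Y)$.}

\medskip

(C) {\it The period map has rank at least $h$ at some point of $B$.}

\medskip

By (A), the surfaces $S_b$ are simply-connected, all classes coming from $Y$
have type $(1,1)$, and $\dim V_b^{2,0}=h$.

We use two general results. The first one is Deligne's theorem: {\it the
monodromy group of the vanishing cohomology of surfaces in a very ample linear
system is either finite or Zariski dense in the orthogonal group.} See
\cite[Sect.~4.4]{Deligne} and \cite[Ch.~10]{PeSt}.

To state the second one, consider any polarized integral variation of Hodge
structure on a non-singular connected algebraic variety. Let $D$ be the orbit of
one of its Hodge structures under the real points of the connected algebraic
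monodromy group, and let $\check D$ be its compact dual. Let $\Phi:\Delta\to D$
be the period map on a small ball $\Delta$ of the base. A {\it weak
Mumford--Tate subdomain} is an orbit $G(\R)x\subset D$, where $G$ is a normal
algebraic $\Q$-subgroup of the Mumford--Tate group $MT_x$ of a point $x\in D$.

\begin{theorem}[{\cite[Theorem 1.1]{BT}}]
\label{thm:AS}
Let $Z\subset\check D$ be an algebraic subvariety, and $N$ an irreducible
analytic component of $\Phi^{-1}(Z)$. If
$\codim_\Delta N<\codim_{\check D}Z$, then $\Phi(N)$ lies in a weak
Mumford--Tate subdomain whose dimension is smaller than $\dim D$.
\end{theorem}

The next theorem is the basis of all our results.

\begin{theorem}
\label{thm:dense}
Assume {\rm (A), (B)} and {\rm (C)}. Let $b_0$ be a real point of $B$ with
$S_{b_0}(\R)=\emptyset$. Then any neighbourhood of $b_0$ contains a real point
$b$ such that $S_b$ has level at most $2$.
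\end{theorem}

\begin{proof}
Let $\Delta\subset B$ be a small ball with centre $b_0$ in real coordinates, and
$\Delta(\R)$ the set of its real points. Over $\Delta$ we identify all the
lattices $H^2(S_b,\Z)$ with one lattice $L$, and all the spaces $V_b$ with one
space $V$. The Hodge filtration on $V\otimes\C$ is
$F^2_b\subset F^1_b=(F^2_b)^\perp$. Over $\Delta(\R)$ the family of manifolds
with involution is trivial. Thus, for $b\in\Delta(\R)$, the surface $S_b$ has no
real points, and $\varphi^\ast$ and the set of quaternionic classes do not
depend on $b$.

Let $V_-\subset V$ be the $(-1)$-eigenspace of $\varphi^\ast$. By
\eqref{eq:rank} and (B),
\begin{equation}
\dim V_-\ge\rk L_--b_2(Y)>h.
\label{eq:Vminus}
\end{equation}
We consider
$$
\cT=\{(b,\lambda)\in\Delta\times(V_-\otimes\C)\ |\ \lambda\in F^1_b\}
$$
and the projection $\Psi:\cT\to V_-\otimes\C$.

For a real $b$, the $\C$-linear extension of $\varphi^\ast$ exchanges
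$V_b^{2,0}$ and $V_b^{0,2}$. If $\eta\in V_b^{0,2}$, then
$\eta-\varphi^\ast\eta$ belongs to $V_-\otimes\C$ and is congruent to $\eta$
modulo $F^1_b$. Thus the map $V_-\otimes\C\to(V\otimes\C)/F^1_b$ is surjective
at $b_0$. Shrinking $\Delta$, we see that $\cT$ is a holomorphic vector bundle
over $\Delta$ of rank $\dim V_--h$. This rank is positive by \eqref{eq:Vminus}.

For a real $b$, the fibre of $\cT$ is $(V_-\otimes\C)\cap V_b^{1,1}$. It is the
complexification of its real part. Hence the set $\cT(\R)$ of pairs
$(b,\lambda)\in\cT$ with both $b$ and $\lambda$ real is a totally real
submanifold of $\cT$, and $\dim_\R\cT(\R)=\dim_\C\cT$. We also see that
$V_b^{1,1}\ne0$, so that $\dim V\ge2h+1\ge5$.

\medskip

We claim that {\it $\Psi$ is a submersion at some point of $\cT$.}

By (C), the period map is not constant. A polarized variation with finite
monodromy on an algebraic variety has locally constant periods, so the monodromy
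group is infinite. By Deligne's theorem, the connected algebraic monodromy group
is $SO(V)$. Therefore $\check D$ is the variety of all isotropic $h$-dimensional
subspaces of $V\otimes\C$.

Choose a very general $b\in\Delta$, which need not be real. Then the
Mumford--Tate group of $\Phi(b)$ contains the connected algebraic monodromy
group $SO(V)$, and $\Phi$ has constant rank $\ge h$ near $b$. The intersection
form is definite on real classes of type $(1,1)$ in $V_{b_0}$. Thus, if $b$ is
close to $b_0$, we can choose $(b,\lambda)\in\cT$ with $\lambda^2\ne0$. The
subvariety $Z\subset\check D$ of subspaces orthogonal to $\lambda$ has pure
codimension $h$, and the fibre $\Psi^{-1}(\lambda)$ is identified with
$\Phi^{-1}(Z)$.

Suppose that this fibre has a component $N$ through $b$ with
$\dim N>\dim B-h$. By Theorem \ref{thm:AS}, we have $\Phi(N)\subset G(\R)x$,
where $G$ is normal in $MT_x$ and the orbit has dimension smaller than $\dim D$.
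The Mumford--Tate group of any point of this orbit lies in $MT_x$. In
particular, $MT_x$ contains $SO(V)$. It is also contained in the group of
similitudes of $V$. Since $\dim V\ge5$, the group $SO(V)$ is almost simple, and
$G$ either contains $SO(V)$ or consists of scalars. The first case is excluded by
the dimension of the orbit. In the second case the orbit is a point, and $\Phi$
is constant on $N$. This is impossible, because the fibre of $\Phi$ has
dimension at most $\dim B-h$ at $b$.

Thus the fibre of $\Psi$ has, at the point $(b,\lambda)$, dimension at most
$\dim B-h=\dim\cT-\dim V_-$. It follows that the generic rank of $\Psi$ is
$\dim V_-$. This proves the claim.

\medskip

The critical points of $\Psi$ form a proper analytic subset of the connected
manifold $\cT$. Such a subset cannot contain $\cT(\R)$. At a non-critical point
of $\cT(\R)$ the restriction $\cT(\R)\to V_-\otimes\R$ is a submersion, since
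the differential of $\Psi$ is the complexification of its differential. The
image of this restriction is invariant under dilations. So it contains a
non-empty open cone $\Omega\subset V_-\otimes\R$. {\it Every class of $\Omega$
has type $(1,1)$ at some point of $\Delta(\R)$.}

Take $c\in L_-$ from Lemma \ref{lem:coset}. Write $c=c'+c''$ with $c'\in V$ and
$c''\in H^2(Y,\Q)$. Then $c'\in V_-$. The group $\Lambda=L\cap V_-$ is a full
lattice in $V_-\otimes\R$, and $\Omega$ contains arbitrarily large balls. Hence
$c'+2\mu\in\Omega$ for some $\mu\in\Lambda$. The class $c+2\mu$ is quaternionic,
and it has type $(1,1)$ at some $b\in\Delta(\R)$. By Lemma \ref{lem:level}, the
level of $S_b$ is at most $2$.
\end{proof}

\subsection{Double solids and sums of five squares}
\label{sec:solids}

From now on $K=\R(x,y,z)$, and $f\in\R[x,y,z]$ is a non-negative polynomial. We
can and do assume that $f$ is not a square in $K$. Since it is non-negative, it
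is not a square in $\C(x,y,z)$ either.

Let $W\to\PP^3$ be a birational morphism over $\R$, where $W$ is non-singular
and projective and $\dv(f)$ has simple normal crossings on $W$. The variety $W$
can be chosen to dominate any given projective model of $K$. If we blow up the
intersection of two components of odd multiplicity, the exceptional divisor has
even multiplicity. Thus we can also assume that the sum $R$ of the components of
odd multiplicity is non-singular. Then $R(\R)=\emptyset$, since $f$ would change
sign near a real point of $R$.

Write $\dv(f)=R-2R'$ and put $\cL=\cO_W(R')$. Then $f$ defines a section $F$ of
$\cL^2$ with divisor $R$. A section of the square of a real line bundle has a
well-defined sign at real points, and $F>0$ on $W(\R)$. The equation $w^2=F$
defines a non-singular double covering
$$
\pi:Y\to W,\qquad w\in H^0(Y,\pi^\ast\cL),\qquad K_Y=\pi^\ast(K_W+\cL).
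$$
We call it a {\it model of the double solid} of $f$, and we denote its involution
by $\tau$. When we say that the double solid is uniruled or rationally connected,
we mean that $Y$ is.

Knebusch's norm theorem \cite{Knebusch} says the following. Let $q$ be a
non-degenerate quadratic form over a field $k$ of characteristic different from
$2$, and let $p\in k[x_1,\dots,x_n]$ be irreducible and monic for the
lexicographic order. Then $pq\cong q$ over $k(x_1,\dots,x_n)$ if and only if $q$
is hyperbolic over the function field of the hypersurface $p=0$. The form
$q=\langle1,1,1,1\rangle$ represents $1$, and it is hyperbolic over any field of
level at most $2$. Thus we get

\begin{lemma}
\label{lem:four}
Let $p\in\R[x,y,z]$ be monic and irreducible. If the surface $p=0$ has level at
most $2$, then $p$ is a sum of four squares in $K$. \qed
\end{lemma}

\begin{proposition}
\label{prop:five}
Let $\pi:Y\to W$ be a model of the double solid of $f$, and $E$ a globally
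generated real line bundle on $W$. Assume that $M=\pi^\ast(\cL\otimes E^2)$ is
very ample and that $(Y,M)$ satisfies {\rm (A), (B)} and {\rm (C)}. Then $f$ is a
sum of five squares in $K$.
\end{proposition}

\begin{proof}
Real sections of $M$ have the form
$$
s=gw-a,\qquad g\in H^0(W,E^2),\quad a\in H^0(W,\cL\otimes E^2).
$$
We put $P=g^2F-a^2$, so that $s\cdot\tau^\ast s=-\pi^\ast P$. Let $g_0$ be the sum
of the squares of a real basis of $H^0(W,E)$. Then $g_0^2F>0$ on the compact set
$W(\R)$. Hence $P>0$ on $W(\R)$ for all $(g,a)$ in a neighbourhood of $(g_0,0)$.
For these pairs $s$ has no real zeros. By Bertini's theorem, some of them define
non-singular surfaces. By Theorem \ref{thm:dense}, one of them defines a
non-singular surface $S$ of level at most $2$. We fix this pair.

We have $\dv(P)=\pi_\ast S$. Either this divisor is divisible by $2$, or it is a
prime divisor birational to $S$. Trivializing $\cL$ and $E$ at the generic point,
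we get from $P$ a non-zero non-negative function
$$
p=\gamma^2f-\alpha^2,\qquad \gamma,\alpha\in K,\quad\gamma\ne0,
$$
whose divisor on $W$ is congruent to $\pi_\ast S$ modulo $2$. Every prime divisor
of the affine space has a proper transform on $W$. It follows that
$p=\kappa r^2p_1$, where $\kappa\in\R$, $r\in K$, and $p_1$ is either $1$ or a
monic irreducible polynomial whose zero surface is birational to $S$. By Lemma
\ref{lem:four}, $p_1$ is a sum of four squares. Then $\kappa>0$, and $p$ is a sum
of four squares too. Thus $f=(\alpha^2+p)/\gamma^2$ is a sum of five squares.
\end{proof}

\section{Non-negative polynomials with a rationally connected double solid}
\label{sec:rc}

To satisfy (C) we need linear systems with at least as many parameters as their
members have holomorphic $2$-forms. As in \cite{Voisin}, they come from a
divisor whose square is negative on the canonical class. We need this divisor to
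be real and to come from $W$.

\begin{lemma}
\label{lem:negative}
If the double solid of $f$ is uniruled, then it has a model $\pi:Y\to W$ with a
nef real divisor $H$ on $W$ such that $(\pi^\ast H)^2\cdot K_Y<0$.
\end{lemma}

\begin{proof}
We run the $\tau$-equivariant minimal model program over $\R$; see \cite{KM} and
\cite{Prokhorov}. For a uniruled threefold it ends with a projective terminal
threefold $Y'$ and an equivariant fibration $\rho:Y'\to Z'$, where $\dim Z'\le2$
and $-K_{Y'}$ is $\rho$-ample. Let $A$ be a $\tau$-invariant ample real divisor
on $Z'$. For large $t$ the $\Q$-divisor $H'=t\rho^\ast A-K_{Y'}$ is ample, and
$$
H'^2\cdot K_{Y'}=t^2(\rho^\ast A)^2\cdot K_{Y'}-2t\,\rho^\ast A\cdot K_{Y'}^2
+K_{Y'}^3 .
$$
This polynomial in $t$ has degree $\dim Z'$, and its leading coefficient is
negative. We fix $t$ so large that its value is negative.

The class of $H'$ is $\tau$-invariant. Therefore a positive multiple of it is
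the pull-back of an ample divisor on $Y'/\tau$. Take a model in which $W$
dominates $Y'/\tau$, and let $H$ be the pull-back of this ample divisor to $W$.
Since $Y$ is normal and $Y'\to Y'/\tau$ is finite, the birational map $Y\to Y'$
is a morphism. The projection formula gives $(\pi^\ast H)^2\cdot K_Y<0$.
\end{proof}

\begin{theorem}
\label{thm:rc}
If the double solid of a non-negative polynomial $f\in\R[x,y,z]$ is rationally
connected, then $f$ is a sum of five squares in $K$.
\end{theorem}

\begin{proof}
Take the model and the divisor $H$ from Lemma \ref{lem:negative}. A non-singular
projective rationally connected variety is simply-connected and has
$H^i(\cO)=0$ for $i>0$. This gives (A).

We write line bundles additively. Choose a real line bundle $E_0$ on $W$ such
that $\cL+2E_0$ is ample. Put
$$
E_1=E_0+tH,\qquad M_1=\pi^\ast(\cL+2E_1).
$$
For every integer $t\ge0$ the bundle $M_1$ is ample. We fix $t$ so large that
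$M_1^2\cdot K_Y<0$. For an odd number $n$ we have
$$
M=nM_1=\pi^\ast(\cL+2E),\qquad\text{where}\quad
E=E_1+\tfrac{n-1}2(\cL+2E_1).
$$
For large $n$, the bundle $E$ is globally generated and $M$ is very ample. Let
$S\in|M|$ be non-singular. Since $H^0(K_Y)=H^1(K_Y)=0$, we have
$$
h=p_g(S)=h^0(K_Y+M)=\tfrac16n^3M_1^3+O(n^2).
$$
Moreover, $b_2(S)=n^3M_1^3+O(n^2)$. Thus (B) holds for large $n$.

Let us check (C). By Green's local Torelli theorem \cite[Theorem 0.1]{Green},
for a non-singular member $S$ of a sufficiently ample linear system the map
$$
H^1(S,T_S)\to\Hom(H^{2,0}(S),H^{1,1}(S))
$$
is injective. The kernel of the Kodaira--Spencer map
$H^0(S,M|_S)\to H^1(S,T_S)$ is the image of $H^0(S,T_Y|_S)$. For large $n$ this
last space is equal to $H^0(Y,T_Y)$, by Serre duality and Serre vanishing. Hence
the rank of the period map is at least $h^0(M)-1-h^0(T_Y)$. By the Riemann--Roch
theorem,
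$$
h^0(M)-h=\chi(M)+\chi(-M)=2-\tfrac12n^2M_1^2\cdot K_Y .
$$
This tends to $+\infty$, so (C) holds for large $n$. Proposition \ref{prop:five}
finishes the proof.
\end{proof}

\section{Non-negative polynomials with a uniruled double solid}
\label{sec:uniruled}

If the double solid is uniruled but not rationally connected, condition (A) can
fail. In this case it is not necessary to subtract a square.

\begin{proposition}
\label{prop:nonrc}
If the double solid of a non-negative polynomial $f\in\R[x,y,z]$ is uniruled and
is not rationally connected, then $f$ is a sum of four squares in $K$.
\end{proposition}

\begin{proof}
Consider the maximal rationally connected fibration $Y\dashrightarrow Z$; see
\cite[Sect.~IV.5]{Kollar}. It is defined over $\R$, and $\tau$ preserves the
subfield $k'=\R(Z)$ of $\R(Y)$. By our assumption, $\dim Z$ is $1$ or $2$. By
\cite{GHS}, the variety $Z$ is not uniruled. Thus $k'$ is not contained in $K$,
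and $\tau$ acts on $k'$ non-trivially. Put $k=k'\cap K$ and write
$k'=k(\sqrt e)$ with $e\in k$. Then
$$
K(\sqrt f)=\R(Y)=K\otimes_kk'=K(\sqrt e).
$$
So $f/e$ is a square in $K$. Also, the fibration defined by $k\subset K$ has, up
to birational equivalence, the same geometric generic fibre as
$Y\dashrightarrow Z$. This fibre is rationally connected and has positive
dimension.

Let $p$ be a monic irreducible factor of $f$ of odd multiplicity. Let $S$ be the
surface $p=0$, and $v$ the corresponding valuation of $K$. The field $\R(S)$ is
not formally real: otherwise the real points of $S$ would be Zariski dense in
$S$, and $f$ would change sign. The number $v(e)$ is odd, so the restriction of
$v$ to $k$ is non-trivial. By Abhyankar's inequality, applied to $K/k$ and to
$k/\R$, its residue field has transcendence degree $\dim Z-1$. Hence the
restriction is given by a prime divisor $\Gamma$ on some non-singular projective
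model $Z_0$ of $k$ (see \cite[Lemma 2.45]{KM}).

Choose $W$ so that $W\to Z_0$ is a morphism. The proper transform of $S$
dominates $\Gamma$, and the morphism is flat over the generic point of $\Gamma$.
Every component of a flat projective specialization of uniruled varieties is
uniruled \cite[Sect.~IV.1]{Kollar}. Thus the components of $S_\C$ are uniruled.
By Corollary \ref{cor:ruled} and Lemma \ref{lem:four}, $p$ is a sum of four
squares.

Up to a positive constant and a square, $f$ is a product of such factors $p$. By
Euler's identity, it is a sum of four squares.
\end{proof}

Together with Theorem \ref{thm:rc}, this gives

\begin{theorem}
\label{thm:uniruled}
A non-negative polynomial $f\in\R[x,y,z]$ whose double solid is uniruled is a sum
of five squares in $\R(x,y,z)$. \qed
\end{theorem}

We remark that there is no restriction here on the degree of $f$, on its
singularities, or on its real zeros.

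\section{Non-singular non-negative polynomials of degree 8}
\label{sec:octic}

Let $f$ be non-negative and non-singular of degree $8$, and let
$F(x_0,x_1,x_2,x_3)$ be its homogenization. We can take $W=\PP^3$ and
$\cL=\cO(4)$. The double solid $Y$ is then a non-singular hypersurface of degree
$8$ in the weighted projective space $\PP(1,1,1,1,4)$. Its canonical class is
trivial. It is simply-connected, $b_2(Y)=1$ and $H^2(Y,\cO_Y)=0$. Thus (A) holds.

We take $E=\cO$. The bundle $M=\pi^\ast\cO(4)$ is very ample. A general member of
$|M|$ is given by $w=a$, where $a$ is a quartic form. It is isomorphic to the
octic surface
$$
S_a=\{F-a^2=0\}\subset\PP^3.
$$
For a non-singular octic, $h=35$ and $h^{1,1}=232$. Thus (B) holds. The space of
quartic forms also has dimension $35$, so there are no spare parameters.
Condition (C) is given by the next lemma.

\begin{lemma}
\label{lem:immersion}
The period map of the family $S_a$ is an immersion at a general $a$.
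\end{lemma}

\begin{proof}
A tangent vector at $a$ is a quartic form $a'$. The corresponding variation of
the equation is $-2aa'$. By Griffiths' local Torelli theorem for hypersurfaces
\cite{Griffiths}, the vector $a'$ is in the kernel of the differential of the
period map only if $aa'$ lies in the Jacobian ideal of $F-a^2$. This means that
$$
aa'=\xi(F-a^2)=\xi(F)-2a\,\xi(a)
$$
for a linear vector field $\xi=\sum c_{ij}x_i\,\partial/\partial x_j$. In
particular, $a$ divides $\xi(F)$.

The forms $\xi(F)$ make up a vector space of dimension at most $16$. A non-zero
form has only finitely many quartic divisors up to scalars. Thus the quartics
which divide some non-zero $\xi(F)$ form a constructible set of dimension at most
$16<35$. For $a$ outside this set we get $\xi(F)=0$. The partial derivatives of
$F$ form a regular sequence of forms of degree $7$, so they have no linear
syzygies. Hence $\xi=0$ and $a'=0$.
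\end{proof}

Applying Proposition \ref{prop:five}, we get

\begin{theorem}
\label{thm:octic}
A non-singular non-negative polynomial $f\in\R[x,y,z]$ of degree $8$ is a sum of
five squares in $\R(x,y,z)$. \qed
\end{theorem}

\section{Application: the number of squares in degrees 4, 6 and 8}
\label{sec:application}

We first recall why four squares are not enough. This is known; the argument is
that of Colliot-Th\'el\`ene \cite{CT}, and we include it for completeness.

\begin{proposition}
\label{prop:lower}
For every even $d\ge4$ there is a non-singular non-negative polynomial
$f\in\R[x,y,z]$ of degree $d$ which is not a sum of four squares in $K$.
\end{proposition}

\begin{proof}
Positive forms of degree $d$ in four variables make up a non-empty open set of
real forms. It is not covered by countably many proper algebraic subsets. By the
Noether--Lefschetz theorem, it contains a form whose zero surface $S$ is
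non-singular and has the Picard group of $S_\C$ generated by a plane section $H$.
We take $H$ real, and we let $f$ be the corresponding polynomial.

Suppose that $f$ is a sum of four squares. Clearing denominators, removing common
factors and reducing modulo $f$, we get a non-trivial zero of
$\langle1,1,1,1\rangle$ over $\R(S)$. It follows that $u\overline u=-1$ for some
$u\in\C(S)$. The divisor of $u$ is opposite to its conjugate, so it has the form
$C-\overline C$. Write $C=mH+\dv(v)$ with $m\in\Z$ and $v\in\C(S)$. Then
$u=\kappa v/\overline v$ for a constant $\kappa\in\C$, and
$u\overline u=|\kappa|^2>0$. This is a contradiction.
\end{proof}

We can now collect our results.

\begin{theorem}
\label{thm:degrees}
Every non-negative polynomial $f\in\R[x,y,z]$ of degree at most $6$, and every
non-singular non-negative polynomial of degree $8$, is a sum of five squares in
$\R(x,y,z)$. In each of the degrees $4$, $6$ and $8$ the number five cannot be
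lowered.
\end{theorem}

\begin{proof}
Let $\deg f\le6$, where $f$ is not a square. Take any model $\pi:Y\to W$ of its
double solid, and let $H$ be the pull-back of a plane to $W$. The degree of $f$
is even, so the plane at infinity is not a branch component. Thus $H^2\cdot R\le6$
and
$$
(\pi^\ast H)^2\cdot K_Y=H^2\cdot(2K_W+R)\le-8+6<0 .
$$
The preimages of general lines therefore give a covering family of curves on
which $K_Y$ is negative. By \cite{MM}, the threefold $Y$ is uniruled, and Theorem
\ref{thm:uniruled} applies. (The same inequality gives Lemma \ref{lem:negative}
directly, so the minimal model program is not needed in these degrees.)

Degree $8$ is Theorem \ref{thm:octic}, and the last statement is Proposition
\ref{prop:lower}.
\end{proof}

\end{document}
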